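# Exotic smooth structures that survive arbitrarily many connected sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakamura proved that infinitely many smooth structures on the elliptic surface $E(n)$ stay distinct after connected sum with any number of oriented manifolds $S^2\times\Sigma$ and $S^1\times Y$. We prove theorems of this kind for a much larger class of summands. The class includes all mapping tori, all nonpositively curved manifolds, all Kähler surfaces with $b_1>0$, and nonorientable manifolds such as $\mathbb{RP}^4$. The price is one fixed auxiliary summand, which we remove in many cases. As a consequence we obtain a closed nonorientable 4-manifold with infinitely many smooth structures, answering a question of Baykur.

## 1. Introduction

Manifolds are smooth and connected unless stated otherwise, and homology is integral. We write $\cong$ for diffeomorphism, $\approx$ for homeomorphism, $\overline V$ for $V$ with reversed orientation, and $\widetilde V$ for the universal cover.

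### Previous results

Nakamura [Na, Theorem 1.1] proved the following. For every $n\ge1$ there are infinitely many smooth structures $E(n)_\sigma$ on $E(n)$ such that the manifolds $E(n)_\sigma\#Z$ are pairwise nondiffeomorphic whenever $Z$ is a connected sum of oriented manifolds $S^2\times\Sigma$ (with $\Sigma$ of positive genus) and $S^1\times Y^3$.

To our knowledge, the best related results are these.

* **Arbitrarily many summands.** The blow-up formula handles negative definite summands [KMT, Fro]. Nakamura's gluing formula [Na, §3] requires $b^+(Z;l)=0$ for a nontrivial rank-one local system $l$. This forces $\chi(Z)+\sigma(Z)\le0$, which excludes hyperbolic manifolds and surfaces of general type.
* **Boundedly many summands.** Stable cohomotopy invariants detect certain sums of at most four manifolds with $b^+>0$ [Bau, IS]. Wu [Wu] constructed the analogous refinement of Nakamura's invariant.
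* **Nonorientable manifolds.** Building on [DHHRS], Baykur [Bay2] found for each $N$ a closed nonorientable 4-manifold, depending on $N$, with at least $N$ smooth structures. Referring to Problem 4.2 of the K3 list, he asks whether one such manifold can have infinitely many. He also explains why the usual invariants fail for connected sums with a nonorientable manifold.

The preprint [Co] obtains exotic copies of manifolds having a cover that embeds in $S^4$. It is conditional on proposed exotic 4-spheres, which we do not use.

### New results

Let $\mathcal Z_0$ be the class of closed 4-manifolds $Z$, **orientable or not**, such that every compact subset of $\widetilde Z$ has a neighbourhood that embeds in $S^4$. This class is closed under connected sum, and it contains (see §2):

* every mapping torus of a closed 3-manifold, in particular every $S^1\times Y$;
* every $S^2$-bundle over a closed surface with $\chi\le0$;
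* every closed 4-manifold of nonpositive sectional curvature;
* $S^4$ and $\mathbb{RP}^4$.

Let $\mathcal Z_+$ consist of all oriented connected sums in which each summand is finitely covered, preserving orientation, by one of the following:

* an oriented member of $\mathcal Z_0$;
* a compact Kähler surface with $b_1>0$;
* a closed oriented 4-manifold with $b^+=0$.

Both classes contain every $Z$ in Nakamura's theorem.

**Theorem A.** *Let $P$ be $E(n)$ with $n\ge1$, or $S^2\times S^2$. There are a closed orientable aspherical 4-manifold $Q$ and smooth manifolds $X_1,X_2,\dots$, all homeomorphic to $P\#Q$, with the following properties.*

1. *For every $Z\in\mathcal Z_0\cup\mathcal Z_+$, the manifolds $X_i\#Z$ are pairwise nondiffeomorphic.*
2. *If $Z\in\mathcal Z_0$ and $H_2(\widetilde Z)$ is generated by embedded spheres, then even the universal covers of the $X_i\#Z$ are pairwise nondiffeomorphic. This applies to every $Z$ in Nakamura's theorem.*

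Taking $Z=\mathbb{RP}^4$ answers Baykur's question.

**Corollary.** *There is a closed nonorientable 4-manifold with infinitely many pairwise nondiffeomorphic smooth structures.*

For oriented sums, the auxiliary summand can be made small or removed.

**Theorem B.** *Let $n\ge3$. Put $P=E(n)$ if $n$ is odd, and $P=E(n)\#\overline{\mathbb{CP}}{}^2$ if $n$ is even.*

1. *The manifold $P\#2(S^1\times S^3)$ has an infinite set of smooth structures that stay pairwise nondiffeomorphic after connected sum with any $Z\in\mathcal Z_+$.*
2. *The manifold $P\#Z$ itself has infinitely many smooth structures in each of the following cases:*
   * *$Z\in\mathcal Z_0$ is oriented and $\pi_1Z$ contains a nonabelian free group;*
   * *$Z$ is an oriented connected sum of two or more manifolds, each a Kähler surface with $b_1>0$ or a member of $\mathcal Z_0$ with infinite fundamental group.*

For example, the sum of $E(3)$ with any positive number of closed oriented hyperbolic 4-manifolds has infinitely many smooth structures.

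**Scope.** We do not construct our smooth structures on the simply connected summand alone. The theorems therefore do not formally contain Nakamura's, and we do not know whether his manifolds $E(n)_\sigma$ survive our larger class of sums. The hypothesis $b_1>0$ on Kähler summands cannot be dropped, because homeomorphic closed oriented 4-manifolds become diffeomorphic after adding enough copies of $S^2\times S^2$ [Go1].

**Method and credit.** We prove adjunction inequalities in infinite covers by embedding their 2-skeleta, piece by piece, in manifolds with nonzero Seiberg–Witten invariants. This embedding property is preserved by connected sums. For Theorem A we build an infinite exotic family that has the property for both orientations.

Genus bounds in open manifolds and covers appear in [Go5, DHHRS], and our use of the reflection trick follows [DHHRS]. Section 4 adapts the cork modifications and torus surgeries of Akbulut and Yasui [AY1, AY2]. Section 6 uses knot surgery [FS] and a cobordism argument in the style of [Bay1].

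## 2. Tame 4-manifolds

We use three known results. The canonical class of a symplectic manifold $N$ is denoted $K_N$.

**(G)** [Go3, Theorem 1.4 and Lemma 1.6]. After rescaling, closed symplectic 4-manifolds can be symplectically summed along symplectic surfaces of equal genus and square zero. The forms are unchanged outside small neighbourhoods of the surfaces. A Lagrangian torus that is nonzero in real homology becomes symplectic after a small perturbation of the form.

**(E)** [El, Theorems 1.1 and 3.2]. A compact symplectic 4-manifold with weakly convex boundary embeds symplectically in a closed one. The complement contains a symplectic surface of square zero, namely the capped-off page of a supporting open book. By stabilising the open book, we may assume this surface has positive genus.

**(SW)** Let $N$ be closed and symplectic with $b^+(N)\ge2$. Let $D$ be closed and oriented with $b_1(D)=b^+(D)=0$. Let $e$ be the Chern class of a spin$^c$ structure on $D$ with $e^2=-b_2(D)$. Then $c=K_N+e$ is a Seiberg–Witten basic class of $N\#D$ ([Ta], [KMT], [Fro, Chapter 14]). Hence, by [KM, MST],
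$$|c(\Sigma)|+\Sigma^2\le 2g-2$$
for every embedded closed oriented surface $\Sigma$ of genus $g\ge1$ with $\Sigma^2\ge0$.

### Definitions

A *model* is a manifold $N\#D$ together with a class $K_N+e$ and a torus $T$, where:

* $N$ is any closed symplectic 4-manifold;
* $D$ and $e$ are as in (SW);
* $T\subset N$ is a symplectic torus of square zero that misses the summing ball.

A *test* in a 4-manifold $V$ is a compact, possibly disconnected, codimension-zero submanifold of $\operatorname{int}V$ built from handles of index at most 2. A test can be shrunk towards its 2-dimensional spine, so it can be isotoped off any locally finite 1-complex. In particular, a test in a compact handlebody can be isotoped into the union of the handles of index at most 2.

For an oriented 4-manifold $V$, let $B(V)$ be the set of homomorphisms $c:H_2(V)\to\mathbb Z$ with the following property:

> Every test $J\subset V$ has an orientation-preserving embedding in some model, missing its torus, such that $c$ and $K_N+e$ agree on $H_2(J)$.

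We call $V$ *tame* if $B(V)\neq\emptyset$.

Elements of $B(V)$ restrict to elements of $B(U)$ for codimension-zero submanifolds $U\subset V$. Conversely, membership in $B(V)$ can be checked on neighbourhoods of compact sets.

**Lemma 2.1.** *If $c_i\in B(V_i)$ for $i=1,2$, then $c_1\oplus c_2\in B(V_1\#V_2)$. The same holds for boundary connected sums.*

*Proof.* Let $J$ be a test in $V_1\#V_2$. It lies in the interior of some $U_1\cup_{S^3}U_2$, where $U_i$ is a compact connected submanifold of the punctured $V_i$ that contains the summing sphere. This union is obtained from $U_1\sqcup U_2$ by attaching a 1-handle and a 4-handle.

Choose handle decompositions of the $U_i$, and let $J_i$ be the union of the handles of index at most 2. After reordering handles, the corresponding part of $U_1\cup U_2$ is $J_1\natural J_2$. We may therefore assume $J=J_1\natural J_2$.

Embed $J_i$ in a model $N_i\#D_i$, compatibly with $c_i$. Sum $N_1$ and $N_2$ along their tori, using neighbourhoods disjoint from the $J_i$, and call the result $N$. A nearby parallel copy of either torus survives as a symplectic torus $T$ disjoint from both $J_i$. Thus $N\#(D_1\#D_2)$ is a model containing $J_1\sqcup J_2$, and its class restricts correctly.

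The complement of $J_1\cup J_2\cup T$ is connected by general position, and each $\partial J_i$ is connected. Joining $J_1$ to $J_2$ by a 1-handle in this complement embeds $J_1\natural J_2$.

Finally, $V_1\natural V_2$ embeds in $V_1\#V_2$, inducing the natural isomorphism on $H_2$. ∎

**Lemma 2.2.**

1. *If $N$ is closed and symplectic, and $F\subset N$ is a symplectic surface of positive genus and square zero, then $K_N\in B(N\setminus F)$.*
2. *If $W$ is compact and symplectic with weakly convex boundary, then $K_W\in B(W)$.*
3. *Every closed oriented $D$ with $b^+(D)=0$ is tame. So is every compact contractible 4-manifold, with either orientation.*

*Proof.* (1) Sum $N$ with $F\times T^2$ along $F\times\{pt\}$, away from a given test. Choose curves $a,a'\subset F$ meeting once, and curves $b,b'\subset T^2\setminus\{pt\}$ meeting once. In the sum, the Lagrangian torus $a\times b$ meets $a'\times b'$ once. By (G) it can be made symplectic. This gives a model with $D=S^4$.

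(2) Combine (E) with (1).

(3) Perform surgery on loops representing a basis of $H_1(D)/\mathrm{torsion}$. The result $D'$ has $b_1=0$, and has the same $b_2$ and signature as $D$. Donaldson's diagonalisation theorem [Do] gives a class $e$ on $D'$ as in (SW).

The linking spheres of the loops have square zero, so they are torsion in $H_2(D')$. The restriction of $e$ to the complement of the loops therefore descends to $H_2(D)$. Every test can be moved off the loops, and it then lies in the model $T^4\#D'$.

A compact contractible 4-manifold embeds in its double, which is a homology sphere. ∎

**Lemma 2.3.** *Let $c\in B(V)$. Every embedded closed oriented surface $\Sigma\subset V$ of genus $g$ satisfies*
$$|c(\Sigma)|+\Sigma^2\le2g.$$
*If $S$ is a generically immersed sphere with $r$ double points and normal Euler number $\epsilon$, then $|c(S)|\le|\epsilon|+4r$.*

*Proof.* Let $U$ be the disc cotangent bundle of a closed oriented surface of genus $h$. Its zero section has square $2h-2$, and $0=K_U\in B(U)$.

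In $V\#U$, tube $\Sigma$ to the zero section. For large $h$ the resulting surface has positive genus and positive square. Its tubular neighbourhood is a test, so by Lemma 2.1 it embeds in a model. Summing with $E(2)$ along the torus, we may assume $b^+\ge2$. Then (SW) gives
$$|c(\Sigma)|+\Sigma^2+2h-2\le2(g+h)-2,$$
which is the first inequality.

For the second, resolve the double points of $S$ to get a surface of genus $r$, and use $S^2\ge-|\epsilon|-2r$. ∎

### Covers of connected sums

Let $V_i\to M_i$ be connected covers, for $i=1,2$. Start with $V_1$, and sum in a copy of $V_2$ at each lift of the summing ball. Sum in a copy of $V_1$ at each lift not yet used, and continue.

The result is a connected cover of $M_1\#M_2$, which we call a *tree sum*. Its second homology is the direct sum of those of the pieces. Each compact subset has a neighbourhood that embeds in a finite connected sum of pieces, so Lemma 2.1 applies to tree sums.

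If the $V_i$ are regular with deck groups $G_i$, then the regular cover of $M_1\#M_2$ with deck group $G_1*G_2$ is a tree sum. In particular, the universal cover is a tree sum of universal covers. Since $S^4\#S^4\cong S^4\cong\overline{S^4}$, it follows that $\mathcal Z_0$ is closed under connected sum.

We can now check the examples in §1. For a closed 3-manifold $Y$, geometrisation shows that $\widetilde Y$ is a tree-like connected sum of copies of $S^3$, $\mathbb R^3$ and $S^2\times\mathbb R$. Its compact subsets therefore embed in $S^3$, and $H_2(\widetilde Y)$ is generated by embedded spheres. A mapping torus of $Y$ has universal cover $\mathbb R\times\widetilde Y$, and $\mathbb R\times S^3\subset S^4$. The other examples have universal cover $S^2\times\mathbb R^2$, $\mathbb R^4$ or $S^4$.

**Proposition 2.4.** *If $Z\in\mathcal Z_0$, then $\widetilde Z$ is tame with either orientation. If $Z\in\mathcal Z_+$, then some cover of $Z$ is tame with the lifted orientation. For a Kähler surface with $b_1>0$, this cover can be chosen regular with infinite deck group.*

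*Proof.* The first statement holds because $S^4$ is tame. By Lemma 2.2(3) and the tree sum construction, it remains to treat a Kähler surface $Z$ with $b_1=2q>0$. Consider its Albanese map [BHPV, §I.13].

*Case 1: the image is a curve.* Then $Z$ fibres over a curve $R$ of genus $q$, with connected fibres.

If the general fibre is a sphere, then $Z$ is a connected sum of an $S^2$-bundle over $R$ and copies of $\overline{\mathbb{CP}}{}^2$. Its universal cover is then tame.

Otherwise, let $V$ be the pullback of $Z$ to $\widetilde R$. A compact subset of $V$ lies over a closed disc in $\widetilde R$. Since $\pi_1R$ is residually finite, this disc embeds in a finite cover of $R$. So a neighbourhood of the compact set embeds in a finite cover of $Z$, missing a smooth fibre. Lemma 2.2(1) gives $K_V\in B(V)$.

*Case 2: the image is a surface.* Let $V$ be the pullback of the universal cover $\mathbb C^q$ of the Albanese torus. The map $V\to\mathbb C^q$ is proper, holomorphic and generically finite.

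In its Stein factorisation $V\to V'\to\mathbb C^q$, the normal surface $V'$ is finite over $\mathbb C^q$, and hence Stein. The map $V\to V'$ is biholomorphic away from a discrete subset of $V'$.

Pull back a smooth strictly plurisubharmonic exhaustion function from $V'$. Its generic sublevel sets are compact and have smooth strictly pseudoconvex boundary. The Kähler form is positive on the complex tangencies, so these boundaries are weakly convex. Lemma 2.2(2) gives $K_V\in B(V)$. ∎

## 3. A counting invariant

Let $\operatorname{Sph}(M)\subset H_2(M)$ be the image of $\pi_2M$.

Let $M$ be a closed 4-manifold, orientable or not, and let $p:V\to M$ be a connected cover with a chosen orientation. A homomorphism $u:\operatorname{Sph}(M)\to\mathbb Z$ is *realised on $V$* if there are $c,c'\in B(V)$ with
$$c-c'=u\circ p_*\quad\text{on }\operatorname{Sph}(V).$$

Let $\Delta(M)$ be the set of homomorphisms realised on some oriented cover. For $d\ge1$, let $n_d(M)$ be the number of elements of $\Delta(M)$ that are divisible by $d$. This number is a diffeomorphism invariant.

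For oriented $M$, define $\Delta^+(M)$ and $n_d^+(M)$ in the same way, allowing only the lifted orientation. The number $n_d^+$ is invariant under orientation-preserving diffeomorphisms.

Zero is realised on every tame cover. Proposition 2.4 therefore gives
$$n_d(Z)\ge1\ \text{ for }Z\in\mathcal Z_0\cup\mathcal Z_+,\qquad n^+_d(Z)\ge1\ \text{ for }Z\in\mathcal Z_+.\tag{3.1}$$

**Lemma 3.1.** *Let $M$, $X$ and $Z$ be closed 4-manifolds.*

1. *The set $\Delta(M)$ is finite. In particular, $n_d(M)\le1$ for all large $d$.*
2. *We have $n_d(X\#Z)\le n_d(X)\,n_d(Z)$. The same holds for $n_d^+$ in the oriented case.*
3. *Let $X$ be oriented, and suppose that some $u\ne0$ divisible by $d$ is realised on a cover $V_X$ with the lifted orientation. Then $n_d^+(X\#Z)\ge2n_d^+(Z)$ for every oriented $Z$. If $u$ is also realised on $\overline{V_X}$, then $n_d(X\#Z)\ge2n_d(Z)$ for every $Z$.*

*Proof.* (1) Choose finitely many generically immersed spheres that generate $\operatorname{Sph}(M)$. A lift of one of them to a cover has no more double points, and has the same normal Euler number up to sign. So Lemma 2.3 bounds every $u\in\Delta(M)$ on these generators, independently of the cover.

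(2) We have $\operatorname{Sph}(X\#Z)=\operatorname{Sph}(X)\oplus\operatorname{Sph}(Z)$. Suppose $(u,v)$ is realised on $V$.

A component of the preimage of the punctured $X$ is a cover $V_X$ of $X$ with a locally finite family of balls removed. Removing these balls does not change $H_2$, and tests can be isotoped off them. Restricting the two classes thus realises $u$ on $V_X$. The same argument applies to $v$.

(3) We prove the second assertion. Let $v\in\Delta(Z)$ be realised on $V_Z$. Form a tree sum of copies of $V_Z$ and $V_X$, starting with $V_Z$ and extending its orientation.

We make one choice in this construction. Suppose a copy of $V_X$ has been attached at a lift $b\subset V_Z$ of the summing ball. Then we attach all further copies of $V_Z$ to it using that same lift $b$. Because $X$ is orientable, every copy of $V_Z$ then receives its given orientation.

The copies of $V_X$ may receive either orientation, but both $u$ and $0$ are realised on each of them. By Lemma 2.1, both $(u,v)$ and $(0,v)$ are realised on the tree sum. This gives the inequality.

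The first assertion is proved in the same way, with lifted orientations throughout. ∎

## 4. An exotic family that is tame in both orientations

**Proposition 4.1.** *Let $P$ be as in Theorem A. There are a compact contractible oriented 4-manifold $C$ and, for each even $k>0$, a compact simply connected oriented 4-manifold $A_k$ with $\partial A_k=\partial C$, such that:*

1. *$A_k\approx P\#C$ relative to the boundary;*
2. *for some nonzero $\tau_k:H_2(A_k)\to\mathbb Z$, the homomorphism $2k\tau_k$ is a difference of two elements of $B(A_k)$, and also a difference of two elements of $B(\overline{A_k})$.*

The proof occupies this section.

### Step 1. Fake handles

The Akbulut cork $W$ is given by a link of two unknots $U,U'$ with linking number one, where $U$ is dotted and $U'$ is 0-framed. Exchanging the dot and the zero gives a manifold $W'$ with the same boundary. Both are contractible. Let $\eta$ be a meridian of $U$. We need three standard facts.

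* $W$ is Stein, and $\eta$ has a Legendrian representative with $tb(\eta)=0$ [AM].
* $\eta$ bounds a disc in $W'$, namely the cocore of the 2-handle. In particular, its 0-framing in the diagram is its Seifert framing.
* $W\cup\overline{W'}\cong S^4$. Indeed, the 0-framed 2-handle along $\eta$ cancels the dotted circle, and the remaining 0-framed unknot cancels the 3-handle.

A *fake handle* is a compact contractible oriented 4-manifold $W_*$ together with an oriented knot $\eta_*\subset\partial W_*$. We attach it along a framed knot $L\subset\partial A$ by identifying tubular neighbourhoods of $\eta_*$ and $L$, matching the Seifert framing with the given one. Equivalently, we form $A\natural W_*$ and attach a 2-handle along $L\#\eta_*$.

The pair $(B^4,\text{unknot})$ is an ordinary 2-handle. Fake handles can be added, by taking the boundary sum of the manifolds and the connected sum of the knots.

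Let $h(p,q)$ be the sum of $p$ copies of $(W,\eta)$ and $q$ copies of $(\overline W,\eta)$. Define $h'(p,q)$ in the same way, using $W'$.

Remove from $S^4=W\cup\overline{W'}$ a neighbourhood in $W'$ of the disc bounded by $\eta$. What remains is a 4-ball containing $W$, and $\eta$ is a 0-framed unknot in its boundary. So $(W,\eta)$ embeds in an ordinary handle, fixing the attaching region. By reflection, so does $(\overline W,\eta)$. Taking sums, we obtain
$$h(p,p)\subset h(p,0)\subset\text{ordinary handle},\qquad \overline{h(p,p)}\cong h(p,p),\tag{4.1}$$
where the embeddings fix the attaching region.

On the other hand, $h'(p,p)$ has the same boundary and the same knot as $h(p,p)$. It *contains* an ordinary handle, because its knot bounds a disc.

### Step 2. The manifolds $A_k$ and $C$

The manifold $P\setminus\operatorname{int}B^4$ is obtained from $T^2\times D^2$ by attaching 2-handles along a framed link
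$$L=L_1\cup\dots\cup L_s\subset T^3$$
whose components generate $H_1(T^3)$.

For $S^2\times S^2$, take the three 0-framed meridians in the Borromean diagram of $T^2\times D^2$. For $E(n)$, use its decomposition into the nucleus and the Milnor fibre of type $(2,3,6n-1)$ ([Go2], [GS, §8.3]). The nucleus is $T^2\times D^2$ with three 2-handles attached along a basis of $H_1(T^3)$, and the Milnor fibre is a 4-ball with 2-handles.

Use coordinates $x,y,\theta\in\mathbb R/2\pi\mathbb Z$ on $T^3=T^2\times\partial D^2$, and put
$$\phi(x,y,\theta)=(x+\theta,\,y,\,\theta).$$
Fix a large integer $p$. It is specified in Step 4 and does not depend on $k$. Define
$$A_k=T^2\times D^2\ \cup\ \big(\text{a copy of }h(p,p)\text{ along each }\phi^k(L_j)\big).$$
The map $\phi^k$ identifies $\partial A_k$ with $\partial A_0$.

Let $P_k$ be the closed manifold obtained from $P$ by regluing $T^2\times D^2$ by $\phi^k$. By (4.1), $A_k$ embeds in the punctured $P_k$. This embedding is a homotopy equivalence, since fake handles are contractible. Hence $A_k$ is simply connected, it has the intersection form of $P_k$, and its boundary is a homology sphere.

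The manifolds $P_k$ and $P$ have the same Euler characteristic and signature. For even $k$, the map $\phi^k$ preserves the Lie spin structure on $T^3$ and acts trivially on $H^1(T^3;\mathbb Z/2)$. It therefore fixes every spin structure, so $P_k$ is spin exactly when $P$ is. Their intersection forms are indefinite, and hence isomorphic.

Now attach copies of $h'(p,p)$ along $L$ to obtain a manifold $A'$. It has the same boundary and homotopy type as $A_0$, and it contains the punctured $P$. Thus $A'\cong P\#C$ for some contractible $C$.

We use the following form of Freedman's classification [FQ, Bo]. Two compact simply connected oriented smooth 4-manifolds with the same homology sphere as boundary and isomorphic intersection forms are homeomorphic relative to the boundary. Applied to $A_k$ and $A'$, this proves (1).

### Step 3. A divisible class

Write $[L_j]=(a_j,b_j,t_j)\in H_1(T^3)$, so that $[\phi^kL_j]=(a_j+kt_j,\,b_j,\,t_j)$. Let $\delta_j$ be the $j$th coordinate of the map
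$$H_2(A_k)\to H_2(A_k,T^2\times D^2)=\mathbb Z^s.$$
By the exact sequence of the pair, the image consists of the vectors $(z_j)$ with
$$\sum z_j(a_j+kt_j)=\sum z_jb_j=0.$$
Put $\tau_k=\sum t_j\delta_j$. Then
$$\sum_j a_j\delta_j=-k\,\tau_k.\tag{4.2}$$

Since the $[L_j]$ generate $H_1(T^3)$, there are integers $z_j$ with $\sum z_j[L_j]=(-k,0,1)$. This vector $(z_j)$ lies in the image, and $\tau_k$ equals 1 on any preimage. So $\tau_k\ne0$.

### Step 4. Symplectic structures

Let $u,v$ be Cartesian coordinates on $D^2$. The Liouville forms
$$\lambda_\pm=u\,dx\pm v\,dy$$
on $T^2\times D^2$ induce opposite orientations. On the boundary they restrict to the contact forms $\alpha_\pm=\cos\theta\,dx\pm\sin\theta\,dy$.

Consider the Luttinger twists (compare [EP])
$$\phi_\pm(x,y,\theta)=\big(x+\theta-\sin\theta\cos\theta,\ \ y\mp\sin^2\theta,\ \ \theta\big).$$
Both are isotopic to $\phi$, and
$$\phi_\pm^*\alpha_\pm=\alpha_\pm+\big(2\cos\theta\sin^2\theta-2\sin^2\theta\cos\theta\big)\,d\theta=\alpha_\pm.$$

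For each sign, choose a Legendrian representative of $L$ with respect to $\alpha_\pm$. Let $f_j^\pm\in\mathbb Z$ be the contact framing of $L_j$ minus its given framing. Applying $\phi_\pm^k$ gives a Legendrian representative of the framed link $\phi^k(L)$ with the **same** numbers $f_j^\pm$. Choose $p$ so that
$$f_j^\pm+p-1\ge|a_j|\qquad\text{for all $j$ and both signs.}$$

Give $A_k$ either orientation, and take the sign for which $\lambda_\pm$ induces that orientation. By (4.1), $A_k$ then embeds, preserving orientation, in the manifold $A_k^\pm$ obtained from $(T^2\times D^2,\lambda_\pm)$ by attaching copies of $h(p,0)$ along $\phi^k(L)$. The embedding identifies the second homology groups and the maps $\delta_j$.

The manifold $A_k^\pm$ is built in two stages. First take the boundary sum of $T^2\times D^2$ with $sp$ copies of the Stein domain $W$. Then attach 2-handles along the knots $\phi^k(L_j)\#\eta\#\cdots\#\eta$, each with $p$ copies of $\eta$.

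Each Legendrian connected sum with $\eta$ raises the contact framing by $tb(\eta)+1=1$. After $f_j^\pm+p-1$ stabilisations, the $j$th attaching framing is therefore one less than the contact framing. So the 2-handles are Weinstein handles, and $A_k^\pm$ is symplectic with convex boundary.

Its first Chern class is represented by the cocycle of rotation numbers [Go4, Proposition 2.3]. Changing the sign of one stabilisation on the $j$th knot changes this class by $2\delta_j$ or $-2\delta_j$, according to the direction of the change. At least $|a_j|$ stabilisations are available on the $j$th knot. Hence there are two such symplectic structures whose canonical classes differ by $-2\sum a_j\delta_j$, which equals $2k\tau_k$ by (4.2).

Both classes lie in $B(A_k^\pm)$ by Lemma 2.2(2). Restricting them to $A_k$ proves (2). ∎

## 5. Proof of Theorem A

Apply Davis's reflection trick to $C$, using a smooth flag triangulation of $\partial C$ and the commutator subgroup of the associated Coxeter group ([Da], [DHHRS, §3]). It produces a closed, smooth, orientable, aspherical 4-manifold $Q$, tiled by copies of $C$ and $\overline C$ called chambers.

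The chambers of $\widetilde Q$ can be ordered so that each meets the union of its predecessors in a 3-ball in the boundary. The union of the first $N$ chambers is therefore PL homeomorphic to their boundary connected sum [DHHRS, Lemmas 3.1 and 3.2].

Replace one positively oriented chamber $C\subset Q$ by $A_k$, leaving a boundary collar unchanged. Call the result $X(k)$. Proposition 4.1(1) gives
$$X(k)\approx P\#Q.$$

The universal cover $\widetilde{X(k)}$ has the same tiling pattern, with chambers $A_k$, $C$ and $\overline C$. A PL homeomorphism between smooth 4-manifolds is homotopic to a diffeomorphism. So $\widetilde{X(k)}$ is exhausted by open sets diffeomorphic to interiors of finite boundary sums of these chambers, and its second homology is the direct sum of copies of $H_2(A_k)$. In particular, $\operatorname{Sph}(X(k))=H_2(A_k)$.

By Proposition 4.1(2) and Lemmas 2.1 and 2.2(3), the nonzero homomorphism $2k\tau_k$ is realised on $\widetilde{X(k)}$ with **both** orientations.

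For each $k$, choose finitely many generically immersed spheres that generate $H_2(A_k)$. Let $\beta_k$ be twice the largest of their bounds $|\epsilon|+4r$ from Lemma 2.3. Choose even integers $0<k_1<k_2<\cdots$ such that
$$2k_j>\beta_{k_i}\qquad\text{whenever } i<j,$$
and put $X_i=X(k_i)$. These choices do not involve $Z$.

**Part (1).** Let $i<j$, and put $d=2k_j$. Every element of $\Delta(X_i)$ is at most $\beta_{k_i}<d$ in absolute value on a set of generators. Hence $n_d(X_i)\le1$. Lemma 3.1 and (3.1) now give
$$n_d(X_i\#Z)\le n_d(Z)<2n_d(Z)\le n_d(X_j\#Z).$$
So $X_i\#Z\not\cong X_j\#Z$.

**Part (2).** Let $V_i$ be the universal cover of $X_i\#Z$. It is a tree sum of copies of $\widetilde X_i$ and $\widetilde Z$. Again let $i<j$ and $d=2k_j$. By Lemma 2.1, $B(V_j)$ contains two distinct elements that are congruent modulo $d$.

The group $H_2(V_i)$ is generated by copies of the chosen spheres in $A_{k_i}$, together with embedded spheres in copies of $\widetilde Z$. The latter have square zero, because their neighbourhoods embed in $S^4$.

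Give $V_i$ either orientation. By Lemma 2.3, two elements of $B(V_i)$ differ by at most $\beta_{k_i}<d$ on every generator. If they are congruent modulo $d$, they are therefore equal. So $V_i\not\cong V_j$. ∎

## 6. Proof of Theorem B

Put $m=n-1\ge2$ and $\mathsf S=S^2\times S^2$. Let $t=8$ if $n$ is odd, and $t=9$ if $n$ is even. Comparing odd intersection forms, Freedman's theorem gives
$$P\approx E(m)\#2\mathsf S\#t\,\overline{\mathbb{CP}}{}^2.\tag{6.1}$$

Write $E(m)=\mathcal N\cup G$, where $\mathcal N$ is the nucleus and $G$ is the Milnor fibre. For a regular fibre $F\subset\mathcal N$, the complement $\mathcal N\setminus\nu F$ is simply connected.

The manifold $G$ is simply connected, and its intersection form has a hyperbolic summand because $m\ge2$. By [FQ, §10.3], there is a topological manifold $G_0$ with
$$G\approx G_0\#\mathsf S.\tag{6.2}$$

### Step 1. Knot surgery with free fundamental group

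Let $Y=\#^2(S^1\times S^2)$. For a null-homotopic knot $\kappa\subset Y$, put
$$\mathcal N_\kappa=(\mathcal N\setminus\nu F)\cup\big(S^1\times(Y\setminus\nu\kappa)\big),$$
gluing the Seifert longitude of $\kappa$ to the meridian of $F$. By van Kampen's theorem, $\pi_1\mathcal N_\kappa=\pi_1Y$, which is free of rank two.

**Lemma 6.1.** *Relative to the boundary,*
$$\mathcal N_\kappa\#\overline{\mathbb{CP}}{}^2\#\mathsf S\ \cong\ \mathcal N\#\overline{\mathbb{CP}}{}^2\#3\mathsf S\#2(S^1\times S^3).$$

*Proof.* Suppose $\kappa'$ differs from $\kappa$ by a crossing change. The exterior of $\kappa'$ is obtained from that of $\kappa$ by $\pm1$ surgery on a crossing circle with linking number zero. This preserves the meridian and the longitude.

Multiply the trace of this surgery by $S^1$, and extend by a product. We obtain a cobordism from $\mathcal N_\kappa$ to $\mathcal N_{\kappa'}$, relative to the boundary, with one 2-handle and one 3-handle.

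Seen from either end, the middle level is obtained by surgery on a crossing circle. This circle is null-homotopic, so the middle level is the connected sum of that end with an $S^2$-bundle over $S^2$. The two such bundles become diffeomorphic after one blow-up. Hence the left side of the lemma is unchanged by crossing changes, and we may assume $\kappa$ is the unknot.

Let $Y^\circ$ be $Y$ minus an open ball. For the unknot, $\mathcal N_\kappa$ is obtained from $\mathcal N$ by replacing a framed circle $S^1\times B^3$ with $S^1\times Y^\circ$. The manifold $\mathcal N\#\overline{\mathbb{CP}}{}^2$ is simply connected and contains a sphere of odd square. Every framed circle in it is therefore isotopic to the standard one in a ball [GS, §5.2].

So the replacement amounts to connected sum with $\partial(D^2\times Y^\circ)$. Finally, $D^2\times Y^\circ$ is a parallelisable 5-dimensional handlebody with two 1-handles and two trivially attached 2-handles. Its boundary is $2\mathsf S\#2(S^1\times S^3)$. ∎

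### Step 2. Symplectic examples

Let $\Sigma$ be a surface of genus $g\ge2$ with one boundary component, and let $a_i,b_i$ be standard curves on it. Consider the product of Dehn twists
$$\psi=t_{a_1}t_{a_2}\prod_{i=3}^g t_{a_i}t_{b_i}.$$

On a punctured torus, the open books with monodromies $t_a$ and $t_at_b$ give $S^1\times S^2$ and $S^3$ respectively, and both have null-homotopic binding. So $(\Sigma,\psi)$ is an open book for $Y$ with null-homotopic binding $\kappa_g$. Put
$$E_g=G\cup\mathcal N_{\kappa_g}.$$

As in [FS], $E_g$ is the symplectic sum of $E(m)$, along $F$, with a genus $g$ surface bundle over $T^2$, along a section. A parallel fibre survives as a symplectic torus, which we still call $F$. We claim that
$$K_{E_g}=d_g\,\mathrm{PD}[F],\qquad d_g=2g+m-2.\tag{6.3}$$

To see this, choose a framing of $T\Sigma$ with winding number zero along every $a_i$ and $b_i$. The map $\psi$ preserves its homotopy class. The vertical tangent bundle of $Y\setminus\nu\kappa_g$ is therefore trivial, so the canonical class vanishes on $S^1\times(Y\setminus\nu\kappa_g)$. It also vanishes on $E(m)\setminus\nu F$.

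Its Poincaré dual thus comes from the separating 3-torus. The second homology of this 3-torus is generated by $F$, by $S^1\times\partial\Sigma$ and by $\partial\nu\kappa_g$. The last two bound in $E_g$, so the dual is a multiple of $[F]$.

A section of $E(m)$ and a fibre of the surface bundle join to form a symplectic surface $R$ of genus $g$, with $R^2=-m$ and $R\cdot F=1$. The adjunction formula for $R$ gives (6.3).

The group $\pi_1E_g$ is free of rank two, and $F$ lifts to $\widetilde E_g$. Given a compact subset of $\widetilde E_g$, choose a lift of $F$ disjoint from it. By residual finiteness, a neighbourhood of their union embeds in a finite cover of $E_g$. That cover is a model, both for the lifted symplectic form and for its negative. Writing $\widetilde K$ for the lifted canonical class, we conclude that
$$\pm\widetilde K\in B(\widetilde E_g).\tag{6.4}$$

### Step 3. Gluing along a graph

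Let $Z$ be as in Theorem B(2). By Proposition 2.4 and the tree sum construction, $Z$ has a regular cover that is tame with the lifted orientation and whose deck group contains a free group of rank two. In the second case of the theorem, we use that a free product of two infinite groups contains such a subgroup.

The same then holds for $Z^*=Z\#t\,\overline{\mathbb{CP}}{}^2$. Denote this cover by $V\to Z^*$. Choose an embedded figure-eight $\Gamma'\subset Z$ whose fundamental group injects into the deck group.

Regard $2(S^1\times S^3)$ as the double of $\natural^2(S^1\times B^3)$, and let $\Gamma_0$ be the figure-eight spine of one half. Homotopic embedded graphs in a 4-manifold are isotopic. We may therefore assume that the diffeomorphism of Lemma 6.1 carries a figure-eight $\Gamma\subset\mathcal N_{\kappa_g}\setminus F$ to $\Gamma_0$. The map $\pi_1\Gamma\to\pi_1E_g$ is then an isomorphism.

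Using an orientation-reversing diffeomorphism $\nu\Gamma\to\nu\Gamma'$, define
$$M_g=(E_g\setminus\nu\Gamma)\cup(Z^*\setminus\nu\Gamma').$$

**The homeomorphism type.** Use (6.2) to move one topological $\mathsf S$ summand from $G$ into $\mathcal N_{\kappa_g}$. Move one $\overline{\mathbb{CP}}{}^2$ summand there as well, and apply Lemma 6.1.

Gluing $2(S^1\times S^3)\setminus\nu\Gamma_0$ to $Z\setminus\nu\Gamma'$ gives back $Z$. Returning one $\mathsf S$ summand to $G_0$ and using (6.1), we obtain
$$M_g\approx E(m)\#2\mathsf S\#t\,\overline{\mathbb{CP}}{}^2\#Z\approx P\#Z.$$

**The smooth type.** Each component of the preimage of $\Gamma'$ in $V$ is a tree. The preimage $\widetilde\Gamma$ of $\Gamma$ in $\widetilde E_g$ is a single tree. Replace the neighbourhood of each tree in $V$ by a copy of $\widetilde E_g\setminus\nu\widetilde\Gamma$. This gives a connected cover $\widehat M\to M_g$.

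Let $\Omega$ be the union of $V$ and these copies of $\widetilde E_g$, glued along the whole thickened trees. It contains $\widehat M$. Since the trees are contractible,
$$H_2(\Omega)=H_2(V)\oplus\bigoplus H_2(\widetilde E_g).$$
Fix $c_0\in B(V)$. Let $c^\pm$ be the restriction to $H_2(\widehat M)$ of the homomorphism that equals $c_0$ on $V$ and $\pm\widetilde K$ on every copy of $\widetilde E_g$.

A compact subset of $\widehat M$ meets only finitely many of the gluing hypersurfaces, and it meets each one over a finite subtree. A thickened finite tree is a 4-ball. A neighbourhood of the compact set therefore embeds in the connected sum of $V$ with finitely many copies of $\widetilde E_g$, formed along such balls. This embedding commutes with the maps to $\Omega$. By (6.4) and Lemma 2.1, $c^\pm\in B(\widehat M)$.

By (6.3), the pair $c^+,c^-$ realises the homomorphism
$$u_g(a)=2d_g\,(a\cdot F),\qquad a\in\operatorname{Sph}(M_g).$$
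Since $\pi_1E_g$ is free, the class $[R]$ is spherical, and a sphere representing it can be moved off $\Gamma$. As $R\cdot F=1$, we have $u_g\ne0$.

Thus $\Delta^+(M_g)$ contains a nonzero element divisible by $2d_g$, and $d_g\to\infty$. By Lemma 3.1(1), a fixed smooth manifold is diffeomorphic to only finitely many $M_g$. This proves Theorem B(2).

### Step 4. The uniform statement

Apply Step 3 to $2(S^1\times S^3)$, obtaining manifolds $M_g\approx P\#2(S^1\times S^3)$. By Lemma 3.1(1), we can choose $g_1<g_2<\cdots$ such that $n^+_{2d_{g_j}}(M_{g_i})\le1$ whenever $i<j$.

Let $Z\in\mathcal Z_+$, let $i<j$, and put $d=2d_{g_j}$. Lemma 3.1 and (3.1) give
$$n_d^+(M_{g_i}\#Z)\le n_d^+(Z)<2n_d^+(Z)\le n_d^+(M_{g_j}\#Z).$$
This excludes orientation-preserving diffeomorphisms.

Finally, $\overline{M_g\#Z}$ contains an embedded sphere of square $+1$, and this sphere lifts to every cover. By Lemma 2.3, $\Delta^+(\overline{M_g\#Z})$ is empty. On the other hand, $\Delta^+(M_h\#Z)$ is nonempty for every $h$. This excludes orientation-reversing diffeomorphisms and proves Theorem B(1). ∎
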